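\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{defin}{Definition}
\newtheorem{oldthm}{Theorem}
\renewcommand{\theoldthm}{\Alph{oldthm}}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\fin}{f^{\mathrm{in}}}
\newcommand{\kin}{k_{\mathrm{in}}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{The motion of thin bubble walls in a collisionless plasma}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive the equation of motion of a thin relativistic bubble wall, including its ballistic friction term, from a double-well wave equation coupled to a Vlasov gas whose particle mass depends on the field. No symmetry is assumed. Well-prepared weak solutions converge, with a rate, for as long as the limiting free boundary problem has a smooth solution.
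\end{abstract}

\section{Introduction}

Our aim is to identify the limit as $\eps\to0$ of the system
\begin{gather}
\eps(u_{tt}-\Delta u)+\frac2\eps(u^2-1)u+U'(u)+\frac12M'(u)\rho=0,
\qquad \rho=\int_{\R^3}f\,\frac{dp}{p^0},\label{wave}\\
\partial_tf+\dv_x\Big(\frac{p}{p^0}f\Big)-\dv_p\Big(\frac{\partial_x[M(u)]}{2p^0}f\Big)=0,
\qquad p^0=\sqrt{|p|^2+M(u)}.\label{vlasov}
\end{gather}
Here $x$ lies in a flat torus $\T^3$ of arbitrary size, $u(t,x)$ is a scalar field, and $f(t,x,p)\ge0$ is the density of a gas of particles with squared mass $M(u)$. This is the collisionless form of the standard kinetic model of a cosmological first-order phase transition \cite{MP,BM,LVV}. It is scaled so that the energy of a wall between the phases $u=\pm1$, the difference of their vacuum energies, and the energy of the gas are all of order one.

We assume that $M$ and $U$ are smooth, that $M'$ and $U'$ have compact support, and that
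\[
M>0,\qquad M'\ge0\ \text{ on }[-1,1],\qquad M_-:=M(-1)<M_+:=M(1).
\]
This includes the Higgs-type mass $M=m^2+g^2(1+u)^2$ with $m>0$, cut off at large $|u|$.

In the absence of the gas, the limit is known from work of Jerrard and of Galv\~ao-Sousa and Jerrard. A model case reads as follows.

\begin{oldthm}[\cite{J,GJ}]\label{A}
Let $f=0$ and $U'(u)=c(1-u^2)$, and let $x\in\R^3$. Let $\Gamma$ be a smooth embedded timelike hypersurface of constant mean curvature $c$, with compact connected time slices, initially at rest. Then \eqref{wave} has solutions that converge in $L^2$, on compact time intervals, to $\pm1$ on the two sides of $\Gamma$.
\end{oldthm}

When $f\ne0$, particles bounce off the wall or cross it, and they transfer momentum to it. Physical arguments going back to \cite{DLHLL,LMT} predict that the mean curvature $H$ of the wall then obeys
\begin{equation}\label{law}
\sigma H=U(1)-U(-1)+\cP,\qquad \sigma=\tfrac43,
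\end{equation}
where the \emph{ballistic pressure} $\cP$ is the momentum transferred per unit time and area. This pressure underlies the criterion of B\"odeker and Moore \cite{BM} for a wall to accelerate indefinitely. Its derivations treat the wall as a rigid, locally planar background. To our knowledge, the problem of deducing \eqref{law} from the evolution equations \eqref{wave}, \eqref{vlasov} has been open, even for spherical bubbles.

We solve this problem for smooth limiting motions. Given any smooth solution $(\bar u,\bar f)$ of the thin-wall system of Section \ref{s.limit}, we show that well-prepared solutions satisfy
\[
\sup_{0\le t\le T}\Big(\|u-\bar u\|_{L^2}^2+\|f-\bar f\|_{L^2}^2\Big)\le C\sqrt\eps .
\]
The gas need not be small, and its particles may meet the wall many times and from both sides. A second theorem constructs such solutions from initial walls of any shape. For a restricted class of masses, it also justifies \eqref{law} when particles arrive exactly at the threshold between reflection and transmission, in which case the limiting density is not smooth.

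Two difficulties are absent from Theorem \ref{A}. First, the force on the wall depends on $f$ in a layer of width $\eps$, whose position we know only to order $\sqrt\eps$. We therefore compare $f$ with a density built from the solution $u$ itself, in a weighted norm that gives extra control inside the layer. Second, the field radiates, and the energy does not make the force $M'(u)\nabla u$ small even away from the wall. We show that this part of the force is, to leading order, a total derivative along the paths of the particles.

For computations of the ballistic pressure we refer to \cite{DLHLL,LMT,BM,BPS,ALV}. Its covariant form and the equation for spherical bubbles are in \cite{LVV}, and they are the basis of the simulations in \cite{LVV,K+}. For $f=0$ and $U=0$, a different construction with sharper estimates is given in \cite{dPJM}. Our functional for the field is a covariant version of the weighted energy of \cite{J}, written with a calibration in the manner of \cite{FLS}. Weights that are monotone across a layer are familiar from the theory of viscous shocks \cite{Go,KV}, and ours is related to the kinetic multipliers of \cite{LP}. The lack of resonance between waves and slower particles was exploited for the Vlasov--Maxwell system in \cite{GS,BGP}. Here it must be used uniformly in $\eps$ and through the wall.

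\subsection{The signed distance and the thin-wall system}\label{s.limit}

We write $X=(t,x)$ and $P=(P^0,p)$. A dot denotes the Minkowski product, of signature $({-}{+}{+}{+})$, and $|\cdot|$ the Euclidean norm. The Minkowski gradients in $X$ and $P$ are $\nabla$ and $\nabla_P$. Thus $\nabla u=(-u_t,\partial_xu)$ and $P\cdot\nabla=P^0\partial_t+p\cdot\partial_x$.

Let $\Gamma$ be a smooth compact embedded timelike hypersurface that divides $[0,T]\times\T^3$ into open sets $\Omega_\pm$, and set $\bar u=\pm1$ in $\Omega_\pm$. Near $\Gamma$ the signed Minkowski distance $z$, positive in $\Omega_+$, is smooth. The vector $\nu=\nabla z$ satisfies $\nu\cdot\nu=1$, and $H=\dv\nu$ on $\Gamma$. Near $\Gamma$ we split momenta as
\[
P=\Pi+k\nu,\qquad k=\nu\cdot P,\qquad \mu=-P\cdot P,\qquad I=-\Pi\cdot\Pi=k^2+\mu .
\]
We identify a density of particles of squared mass $M_\pm$ with a function on the shell $\{P^0>0,\ \mu=M_\pm\}$.

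\begin{defin}
A \emph{smooth solution of the thin-wall system} consists of $\Gamma$ and functions $0\le f_\pm\in C^\infty(\overline{\Omega}_\pm\times\R^3)$, vanishing for large $|p|$, with the following properties. They solve $P\cdot\nabla f_\pm=0$ on their shells. On $\Gamma$ they satisfy the laws of reflection and refraction
\begin{equation}\label{snell}
\begin{aligned}
f_-\big(\Pi+\sqrt{I-M_-}\,\nu\big)&=f_-\big(\Pi-\sqrt{I-M_-}\,\nu\big)&&\text{if }M_-\le I<M_+,\\
f_-\big(\Pi\pm\sqrt{I-M_-}\,\nu\big)&=f_+\big(\Pi\pm\sqrt{I-M_+}\,\nu\big)&&\text{if }I\ge M_+.
\end{aligned}
\end{equation}
Finally, \eqref{law} holds with
\begin{equation}\label{pressure}
\cP=\int k^2f_-\,\frac{dp}{P^0}-\int k^2f_+\,\frac{dp}{P^0}.
\end{equation}
We then set $\bar f=f_\pm$ in $\Omega_\pm$.
\end{defin}

Fix an even cutoff $\chi=\chi(z)$ with small support, equal to $1-z^2$ near $0$ and with $0\le\chi<1$ for $z\ne0$. Put $\vartheta=\int_0^z\chi$, extended by constants to the rest of $\Omega_\pm$, and $\xi=\nabla\vartheta=\chi\nu$. Then $|\vartheta|$ is comparable to the distance to $\Gamma$, and $1-\chi^2\approx\vartheta^2$. Fix also a smooth future-directed unit timelike field $\tau$ with $\tau\cdot\xi=0$. For example, normalize $\partial_t-\tilde\chi\,(\partial_t\cdot\nu)\nu$, where $\tilde\chi$ is a cutoff equal to $1$ on $\supp\chi$.

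With the notation $s_\pm=\max(\pm s,0)$, define
\begin{equation}\label{defect}
a=(1-u^2)_+,\qquad b=\nabla u-\frac a\eps\xi,\qquad
D=\eps|b|^2+\frac1\eps\Big(\vartheta^2a^2+(u^2-1)_+^2\Big).
\end{equation}
The defect $D$ bounds, up to a constant, the energy density of $u$ multiplied by $\vartheta^2$. It also measures the failure of the first-order equation satisfied by the profile $\tanh(\vartheta/\eps)$.

\subsection{Main Theorems}

\begin{defin}
An \emph{admissible solution} is a distributional solution of \eqref{wave}, \eqref{vlasov} with $u\in C(\R;H^1)\cap C^1(\R;L^2)$, with $f\ge0$ bounded and weak-$*$ continuous in $t$, and with $\sup_t\iint|p|f<\infty$. We also require a weak-$*$ continuous solution $h$ of \eqref{vlasov}, for the same $u$, such that
\[
f^2\le h\le\|f\|_\infty f,\qquad h(0)=f(0)^2 .
\]
\end{defin}

For classical or renormalized solutions one takes $h=f^2$. By Proposition \ref{p.exist} below, admissible solutions exist for all data with $f(0)$ bounded and with finite energy
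\[
\mathcal E=\int\Big(\frac\eps2|\nabla u|^2+\frac{(1-u^2)^2}{2\eps}+U(u)\Big)dx+\iint p^0f\,dp\,dx .
\]

\begin{thm}\label{main}
Fix a smooth solution of the thin-wall system on $[0,T]$, and a number $A$. Let $\eps\in(0,\frac12]$, and let $(u,f)$ be an admissible solution with $f\le A$ and $\mathcal E(0)\le A$. Put
\[
\delta=\Big(\int D\,dx+\|u-\bar u\|^2_{L^2}+\iint(1+|p|)\,|f-\bar f|\,dp\,dx\Big)\Big|_{t=0},
\]
and assume $\delta\le1$. Then for all $t\in[0,T]$,
\[
\int D\,dx\le C(\delta+\eps),\qquad
\|u-\bar u\|_{L^2(\T^3)}^2+\|f-\bar f\|_{L^2(\T^3\times\R^3)}^2\le C(\delta+\eps)^{1/2},
\]
where $C$ does not depend on $\eps$ or on $(u,f)$.
\end{thm}

If $u$ has the same Cauchy data as $\tanh(\vartheta/\eps)$ and $f(0)=\bar f(0)$, then $b(0)=0$, the energy is bounded, and $\delta=O(\eps)$. So every smooth solution of the thin-wall system is a limit of solutions of \eqref{wave}, \eqref{vlasov}.

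We next consider a wall that runs into a given gas. Let $\fin\ge0$ be a smooth solution of $P\cdot\nabla\fin=0$ on the shell $\mu=M_-$ over $\R\times\T^3$, vanishing for large $|p|$. With $k_*=(M_+-M_-)^{1/2}$, the pressure predicted in \cite{LVV} is
\begin{equation}\label{Pin}
\cP_{\rm in}(X,\nu)=\int_{0<k<k_*}2k^2\fin\frac{dp}{P^0}
+\int_{k>k_*}k\Big(k-\sqrt{k^2-k_*^2}\Big)\fin\frac{dp}{P^0}.
\end{equation}

\begin{thm}\label{second}
For any smooth domain in $\T^3$, and any smooth initial normal velocity of its boundary of modulus less than $1$, equation \eqref{law} with $\cP=\cP_{\rm in}$ has a smooth solution $\Gamma$ for small $|t|$. Let $\Sigma$ be the part of $\supp\fin$ that lies over $\Gamma\cap\{t=0\}$, and assume $k>0$ on $\Sigma$.
\begin{itemize}
\item[(i)] If $k\neq k_*$ on $\Sigma$, then for small $T$ the hypersurface $\Gamma$ is the wall of a smooth solution of the thin-wall system.
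\item[(ii)] Suppose instead that $\supp M'\subset(-1,1)$, and that the Hessian of $z$ satisfies $z''(\Pi,\Pi)>0$ at the points of $\Sigma$ where $k=k_*$. Then there is $T>0$, independent of $\eps$, with the following property. Every admissible solution for which $u$ has the Cauchy data of $\tanh(\vartheta/\eps)$, $f(0)=\fin 1_{\Omega_-}$, and $f\le\sup\fin$, satisfies
\[
\int D\,dx\le C\eps^{1/2},\qquad \|u-\bar u\|_{L^2}^2\le C\eps^{1/4}\qquad(0\le t\le T).
\]
\end{itemize}
\end{thm}

The Hessian condition says that a particle which barely crosses the wall does not immediately return to it.

Now let $\fin=n(|p|)$, and let $\Omega_+$ be an expanding ball of radius $\varrho(t)$. With $\gamma=(1-\dot\varrho^2)^{-1/2}$, equation \eqref{law} becomes
\begin{equation}\label{ode}
\sigma\Big(\frac{d\gamma}{d\varrho}+\frac{2\gamma}{\varrho}\Big)=U(-1)-U(1)-\cP_{\rm in}(\gamma).
\end{equation}
We recover the criterion of \cite{BM}, which is expressed by the sign of
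\[
\mathcal B=U(-1)-U(1)-\frac{M_+-M_-}{2}\int\frac{n(|p|)\,dp}{\sqrt{|p|^2+M_-}}.
\]

\begin{cor}\label{runaway}
There are $\gamma_0,\varrho_0$ with the following properties. If $\mathcal B\le0$, then $\gamma$ decreases along \eqref{ode} whenever $\gamma\ge\gamma_0$. If $\mathcal B>0$, $\gamma(0)>\gamma_0$ and $\varrho(0)>\varrho_0$, then the solution exists for all $t\ge0$ and $\gamma/\varrho\to\mathcal B/(3\sigma)$. In this case Theorem \ref{main} applies to the bubble on every interval $[0,T]$, on any torus large enough to contain it.
\end{cor}

Our results have definite limits. We do not treat collisions or massless particles. Nor do we treat an untruncated thermal gas ahead of a moving wall, which contains both grazing and threshold particles. In Theorem \ref{main}, a tail of such particles in the initial data is allowed only as a contribution to $\delta$.

\subsection{Prior results, and weak solutions}

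We need two standard facts from kinetic theory; see \cite{DL} and \cite[Sections 2, 3]{CR}. The first is the inequality
\begin{equation}\label{interp}
\Big(\int\phi\,\frac{dp}{p^0}\Big)^2\le C\|\phi\|_\infty\int p^0\phi\,dp\qquad(\phi\ge0).
\end{equation}
It shows that $\rho\in L^\infty(\R;L^2)$ for admissible solutions. The second is the averaging lemma: if $\phi$ and $g$ are bounded in $L^2_{\rm loc}$ and
\begin{equation}\label{aver}
\partial_t\phi+(1+|p|^2)^{-1/2}p\cdot\partial_x\phi=\dv_pg,
\end{equation}
then the integral of $\phi$ against a fixed function in $C_c^\infty(\R^3_p)$ is bounded in $H^{1/4}_{\rm loc}$. Existence follows by the method of those papers.

\begin{prop}\label{p.exist}
All data with $u(0)\in H^1$, $u_t(0)\in L^2$, $0\le f(0)\le A$ and finite energy launch an admissible solution with $f\le A$.
\end{prop}

\begin{proof}
Approximate $f(0)$ in $L^1((1+|p|)\,dp\,dx)$ by functions in $C_c^\infty$ with values in $[0,A]$. Let $\eta_j\ge0$ be even mollifiers in $x$. Replace $M(u)$ by $m_j=\eta_j*M(u)$ in \eqref{vlasov} and in $p^0$, and replace $\rho$ by $\eta_j*\rho$ in \eqref{wave}. For fixed $j$, the map $u\mapsto m_j$ is bounded and Lipschitz from $L^2$ into every $C^l$. By the method of characteristics, $u\mapsto\eta_j*\rho$ is then bounded and Lipschitz from $C_tL^2$ to $C_tL^\infty$ on bounded time intervals. The usual contraction argument for the cubic wave equation gives a local solution $(u^j,f^j)$. It is global because the regularized energy is conserved. Both $f^j$ and $(f^j)^2$ solve the regularized Vlasov equation.

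Along a subsequence, $u^j\to u$ and $m_j\to M(u)$ in $C_{\rm loc}L^2$ and weakly in $H^1_{\rm loc}$. The equation makes $f^j$ and $(f^j)^2$ weakly equicontinuous in time. So we may assume that $f^j(t)\rightharpoonup f(t)$ and $f^j(t)^2\rightharpoonup h(t)$ for every $t$. Taking $A=\|f(0)\|_\infty$, we get $f^2\le h\le Af$.

Substitute $p=m_j^{1/2}p'$. As functions of $(X,p')$, both $m_j^{3/2}f^j$ and $m_j^{3/2}(f^j)^2$ satisfy \eqref{aver} with $|g|\le C(1+|p'|)|\nabla m_j|$. Their averages are therefore compact in $L^2_{\rm loc}$. By uniform approximation with sums of products, the $p$-integrals of $f^j$ and $(f^j)^2$ against any continuous compactly supported function of $(X,p,m_j)$ converge in $L^2$. This lets us pass to the limit in \eqref{vlasov}. The energy controls the contribution of large $p$ to $\rho$, so we can also pass to the limit in \eqref{wave}. Finally $u_{tt}-\Delta u\in L^\infty L^2$, which gives the continuity of $u$ in time.
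\end{proof}

From now on, when a function of $(X,P)$ is integrated along a solution, it is evaluated at $P=(p^0,p)$, so that $\mu=M(u)$. The gradient $\nabla$ acts at fixed $P$. We set
\[
\cT=P\cdot\nabla-\tfrac12\nabla M(u)\cdot\nabla_P,\qquad dm=\frac{dp\,dx\,dt}{p^0},
\]
where $\nabla M(u)=M'(u)\nabla u$, and $\int_0^t\cdots dm$ denotes the integral over $[0,t]\times\T^3\times\R^3$.

\begin{lem}\label{l.test}
For an admissible solution and $\phi\in\{1,f,h\}$,
\begin{equation}\label{test}
\Big[\iint\phi\Lambda\,dp\,dx\Big]_0^t=\int_0^t\phi\,\cT\Lambda\,dm .
\end{equation}
Here $(X,p)\mapsto\Lambda(X,p^0,p)$ is assumed to vanish for large $|p|$, to belong to $C_tL^1$, and to have $X$-derivatives in $L^1$ and $p$-derivatives in $L^2$, given by the chain rule. For $\phi=f$, \eqref{test} also holds for $\Lambda\in C^1$ with $|\Lambda|+|\nabla\Lambda|\le C(1+|P|)$ and $|\nabla_P\Lambda|\le C$. The energy $\mathcal E$ is conserved.
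\end{lem}

\begin{proof}
The constant $1$ solves \eqref{vlasov}, and by the chain rule \eqref{test} is the weak form of \eqref{vlasov}. Since $\phi$ is bounded and $\nabla M(u)\in L^2$, mollification extends the weak form to the first class of functions. For the second, cut off at large $|p|$ and use dominated convergence, noting that $|\nabla M(u)|\rho\in L^1$. Taking $\Lambda=P^0$ and adding the energy identity for \eqref{wave} gives the conservation of $\mathcal E$.
\end{proof}

Below, constants implied by $\lesssim$, $\approx$ and $O(\cdot)$ do not depend on $\eps$ or on the solution. Under the hypotheses of either theorem, for all $t\in\R$,
\begin{equation}\label{apriori}
\int\Big(\eps|\nabla u|^2+\frac{(1-u^2)^2}\eps+\rho^2\Big)dx\lesssim1.
\end{equation}

\section{A comparison density}\label{s.F}

Inside the wall, particles take every mass between the two bulk values. In this section we extend $\bar f$ to those masses. Let $\cA=\{P:P^0>0,\ M_-\le\mu\le M_+\}$. For a function $F(X,P)$, let $\rho_F(X,\mu)=\int F\,dp/P^0$, the integral being taken over the shell of squared mass $\mu$.

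\begin{prop}\label{p.F}
Let $f_\pm$ be smooth on $\overline\Omega_\pm\times\R^3$, vanish for large $|p|$, and satisfy \eqref{snell}. There is a smooth function $F(X,P)$, vanishing for large $|p|$, such that
\begin{align}
F&=f_\pm\quad\text{ for }X\in\overline\Omega_\pm,\ \mu=M_\pm,\label{F1}\\
\nu\cdot\nabla_PF&=0\qquad\text{for }X\in\Gamma,\ P\in\cA.\label{F2}
\end{align}
On $\Gamma$, the pressure \eqref{pressure} is given by
\begin{equation}\label{F3}
\cP=\int_\cA F\,dP=\frac12\int_{M_-}^{M_+}\rho_F\,d\mu .
\end{equation}
\end{prop}

\begin{proof}
For $X\in\Gamma$ and $I\ge M_-$, let $F_e(X,\Pi)$ and $F_o(X,\Pi)$ be half the sum and half the difference of the numbers $f_-(X,\Pi\pm\sqrt{I-M_-}\,\nu)$. A smooth even function is a smooth function of the square of its argument, with smooth dependence on parameters \cite{W}. Hence $F_e$ is smooth up to $I=M_-$, and we extend it smoothly. The function $F_o$ is smooth for $I>M_-$. By \eqref{snell} it vanishes for $I\le M_+$, so it vanishes to infinite order at $I=M_+$.

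Choose a smooth function $s$ with $s(y)=\sign y$ for $|y|\ge1$, and put
\[
F_0=F_e+F_o\,s\big(k/\sqrt{I-M_+}\big),
\]
where the last term is zero for $I\le M_+$. This function is smooth. In $\cA$ we have $k^2\ge I-M_+$, so there $F_0$ is locally independent of $k$. By \eqref{snell} it equals $f_\pm$ on the two shells. Cut $F_0$ off at large $|P|$ without changing it on $\cA$. Extend $F_0$ and $f_\pm$ smoothly to all $X$, and set
\[
F=F_0+\sum_\pm c_\pm(\mu)\Big(f_\pm(X,p)-F_0\big(X,\sqrt{|p|^2+M_\pm},p\big)\Big),
\]
with $c_\pm$ smooth, $c_\pm(M_\pm)=1$ and $c_\pm(M_\mp)=0$. The sum vanishes for $X\in\Gamma$, so \eqref{F1} and \eqref{F2} hold.

The second equality in \eqref{F3} follows from $dP=dp\,d\mu/(2P^0)$. For the first, \eqref{F2} gives $F=\dv_P(kF\nu)$ in $\cA$. Since $\nu\cdot\nabla_P\mu=-2k$, the divergence theorem yields \eqref{pressure}.
\end{proof}

Suppose now that we have a smooth solution of the thin-wall system. At $\mu=M(u)$,
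\begin{equation}\label{Ferr}
|\xi\cdot\nabla_PF|\lesssim|\vartheta|+(u^2-1)_+,\qquad
|P\cdot\nabla F|\lesssim|1-u^2|+|\vartheta|1_{\{u\bar u\le0\}}.
\end{equation}
The first bound follows from \eqref{F2}, because $P$ is within $O((u^2-1)_+)$ of $\cA$. For the second, if $\pm u\ge0$ then $P$ is within $O(|1-u^2|)$ of the shell $\mu=M_\pm$. On that shell $P\cdot\nabla F$ vanishes for $X\in\overline\Omega_\pm$, and it is $O(|\vartheta|)$ everywhere.

\section{A weighted energy for the field}\label{s.field}

We show here that the defect can grow only at a bounded rate, except for one term which describes the exchange of energy with the gas. Put $\Psi(s)=\int_{-1}^s(1-y^2)_+dy$ and
\begin{gather*}
\ell=\frac\eps2\,b\cdot b+\frac{(1-u^2)^2-\chi^2a^2}{2\eps},\qquad
\mathcal J=\ell\tau-\eps(\tau\cdot b)b,\\
\Theta_1(t)=\int\mathcal J^0dx,\qquad
\Theta_2(t)=\int\vartheta\big(\Psi(\bar u)-\Psi(u)\big)\tau^0dx .
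\end{gather*}
The quadratic form $\frac12(b\cdot b)\tau^0-(\tau\cdot b)b^0$ is positive definite, since $\tau$ and $\partial_t$ are both future timelike. Therefore
\begin{equation}\label{coercive}
\Theta_1\approx\int D\,dx,\qquad
\int|\vartheta|1_{\{u\bar u\le0\}}dx\lesssim\Theta_2\lesssim\|u-\bar u\|_{L^2}^2 .
\end{equation}

\begin{prop}\label{p.field}
Suppose that $\rho_F$ is continuous, that it is smooth in $X$ uniformly in $\mu$, and that \eqref{law} holds with $\cP$ given by \eqref{F3}. Put $\tilde\rho=\rho-\rho_F(X,M(u))$. There is a function $Z(t)$ with $|Z|\le\frac12\Theta_1+C(\Theta_2+\eps)$ such that
\begin{align}
\big[\Theta_1+Z\big]_0^t&\le C\eps+C\int_0^t(\Theta_1+\Theta_2)-\frac12\int_0^t\!\!\int\tilde\rho\;\tau\cdot\nabla M(u)\,dx\,dt,\label{T1}\\
\big[\Theta_2\big]_0^t&\le C\int_0^t(\Theta_1+\Theta_2).\label{T2}
\end{align}
\end{prop}

We begin with an identity. Write $R=U'(u)+\frac12M'(u)\rho$ and $\tau'(y,y')=y'\cdot(y\cdot\nabla)\tau$.

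\begin{lem}\label{l.div}
In the sense of distributions,
\[
\dv\mathcal J=(a\dv\xi-R)\,\tau\cdot\nabla u+\ell\dv\tau-\eps\tau'(b,b).
\]
\end{lem}

\begin{proof}
Let $L=\frac\eps2\nabla u\cdot\nabla u+\frac1{2\eps}(1-u^2)^2$. Since $\tau\cdot\xi=0$ and $\xi\cdot\xi=\chi^2$, we have $\ell=L-a\,\xi\cdot\nabla u$ and $\mathcal J=\mathcal J_1-\mathcal J_2$, where
\[
\mathcal J_1=L\tau-\eps(\tau\cdot\nabla u)\nabla u,\qquad
\mathcal J_2=(\xi\cdot\nabla\Psi(u))\tau-(\tau\cdot\nabla\Psi(u))\xi .
\]
The local energy identity holds because $u_{tt}-\Delta u\in L^\infty L^2$. It reads
\[
\dv\mathcal J_1=-R\,\tau\cdot\nabla u+L\dv\tau-\eps\tau'(\nabla u,\nabla u).
\]
In $\dv\mathcal J_2$ the second derivatives of $\Psi(u)$ cancel, which leaves
\[
\dv\mathcal J_2=a\nabla u\cdot\big((\tau\cdot\nabla)\xi-(\xi\cdot\nabla)\tau+\xi\dv\tau-\tau\dv\xi\big).
\]
Subtracting, we obtain the first two terms of the lemma together with
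\[
-\eps\tau'(b,\nabla u)-a\nabla u\cdot(\tau\cdot\nabla)\xi .
\]
Since $\tau\cdot\xi=0$ and $\xi$ is a gradient, $\tau'(b,\xi)=-b\cdot(\tau\cdot\nabla)\xi$. Also $2\xi\cdot(\tau\cdot\nabla)\xi=\tau\cdot\nabla\chi^2=0$. Substituting $\nabla u=b+a\xi/\eps$, we see that the last display equals $-\eps\tau'(b,b)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.field}]
Because $\tau\cdot\nabla\vartheta=0$,
\[
\dv\big(\vartheta(\Psi(\bar u)-\Psi(u))\tau\big)=\vartheta(\Psi(\bar u)-\Psi(u))\dv\tau-\vartheta a\,\tau\cdot b .
\]
The last term is $O(D)$, which proves \eqref{T2}.

Next we claim that
\begin{equation}\label{L1}
\int|1-u^2|\,dx\lesssim\eps+(\eps\Theta_1)^{1/2}.
\end{equation}
The field $y=\xi-(\xi^0/\tau^0)\tau$ has no time component, and $y\cdot\xi=\chi^2$. If $\hat u$ is the truncation of $u$ to $[-1,1]$, then $\chi^2a=\eps\,y\cdot\nabla\hat u-\eps\,y\cdot b\,1_{\{|u|<1\}}$. Integration by parts gives $\int\chi^2a\lesssim\eps+\eps\int|b|$. Since $|1-u^2|-\chi^2a\lesssim(\eps D)^{1/2}$, the claim follows.

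Now define
\[
V_0(X,s)=U(s)-U(-1)+\frac12\int_{M_-}^{M(s)}\rho_F(X,\mu)\,d\mu-\Psi(s)\dv\xi,
\]
and let $V_1=\dv(V_0\tau)$, computed at fixed $s$. Both functions are Lipschitz and vanish at $s=-1$. On $\Gamma$ we have $\dv\xi=H$, so \eqref{law} says precisely that $V_0(X,1)=0$ there. The same is true of $V_1$, as $\tau$ is tangent to $\Gamma$. Hence $|V_j(X,u)-V_j(X,\bar u)|\lesssim|1-u^2|+|\vartheta|1_{\{u\bar u\le0\}}$, and by \eqref{coercive} and \eqref{L1},
\begin{equation}\label{Vj}
\int|V_j(X,u)-V_j(X,\bar u)|\,dx\le\tfrac12\Theta_1+C(\Theta_2+\eps),\qquad j=0,1.
\end{equation}
Since $a\dv\xi-R=-\partial_sV_0(X,u)-\frac12M'(u)\tilde\rho$, Lemma \ref{l.div} gives
\[
\dv\Big(\mathcal J+\big(V_0(X,u)-V_0(X,\bar u)\big)\tau\Big)
=-\tfrac12\tilde\rho\,\tau\cdot\nabla M(u)+V_1(X,u)-V_1(X,\bar u)+O(D).
\]
We integrate and use \eqref{Vj}. This proves \eqref{T1} with $Z=\int(V_0(X,u)-V_0(X,\bar u))\tau^0dx$.
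\end{proof}

\section{A decomposition of the force}\label{s.force}

We now split $\nabla u$ into a nonnegative multiple of $\xi$, a derivative along particle paths, and errors. Let $F$ be as in Proposition \ref{p.F}, and let $P$ range over a fixed compact set of future timelike vectors.

\begin{prop}\label{p.force}
There are functions $0\le\omega(X,P)\le\frac32$, $\beta(X)\ge(1+D/\eps)^{1/2}$ and $S(X)\ge0$, and a vector field $B(X,P)$, such that for almost every $X\in[0,T]\times\T^3$,
\begin{gather}
\nabla u=\frac\omega\eps\,\xi-(P\cdot\nabla)B+O\big(\omega^{1/2}\beta+\eps\beta^2+S\big),\label{split}\\
|B|+|\nabla_PB|+|\vartheta|\,\omega^{1/2}\lesssim\eps\beta,\qquad a\lesssim\omega^{1/2}+\eps\beta.\label{point}
\end{gather}
For $t\in[0,T]$,
\begin{equation}\label{integ}
\int\eps\beta^2dx\lesssim1,\qquad
\int_0^t\!\!\int(\eps\beta^2+S^2)\lesssim\eps+\int_0^t\!\!\int(D+\tilde\rho^2).
\end{equation}
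Moreover, $B$ is a smooth function of $P$ with values in $H^1\cap C_tL^2$.
\end{prop}

\begin{proof}
Extend $\tau,\xi,\vartheta$ and $F$ continuously to all times, making them independent of $t$ for $t\le0$ and for $t\ge T$. Define $b,D,\tilde\rho$ for all times by the same formulas, and regard all functions as periodic in $x$. By \eqref{apriori}, $\int(D+\tilde\rho^2)dx\lesssim1$ for every $t$.

\paragraph{1. An elliptic equation for $u$.}
For the moment let $\tau$ be a constant unit future timelike vector, and put $E=-\tau\cdot P$ and
\[
Q=\Delta-\partial_t^2+\frac2E(P\cdot\nabla)(\tau\cdot\nabla).
\]
In the rest frame of $\tau$ this is $\partial_t^2+2(v\cdot\partial_x)\partial_t+\Delta$, where $v$ is the velocity of the particle. It is elliptic, because $|v|<1$. The fundamental solution $K$ of $4-Q$ on $\R^4$ is obtained from the Bessel kernel by a linear change of variables. So $K>0$ and $\int K=\frac14$, and $K\gtrsim1$ on the unit ball. Moreover $K$, $\nabla K$ and their derivatives in the parameters $(\tau,P)$ are
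\[
O\Big(\frac{N(Y)}{1+|Y|^2}\Big),\qquad N(Y):=|Y|^{-3}\exp(-c|Y|)\in L^1(\R^4),
\]
uniformly for parameters in a compact set. We write $K_\eps=\eps^{-4}K(\cdot/\eps)$, and similarly for other kernels.

By \eqref{wave},
\[
(4-\eps^2Q)u=6u-2u^3-\eps R-\frac{2\eps^2}E(P\cdot\nabla)(\tau\cdot\nabla u).
\]
Convolving with $K_\eps$ and taking the gradient, we find
\begin{equation}\label{exact}
\nabla u=6K_\eps*\big((1-u^2)\nabla u\big)-(\nabla K)_\eps*R-(P\cdot\nabla)\hat B,
\qquad \hat B=\frac{2\eps}E(\nabla K)_\eps*(\tau\cdot\nabla u).
\end{equation}
The function $\hat B$ and its parameter derivatives are obtained from $\nabla u$ by operators of order $-1$ with exponentially decaying kernels. So they lie in $H^1_{\rm loc}\cap C_tL^2$. All terms in \eqref{exact} depend smoothly on $(\tau,P)$. By Sobolev embedding in the parameters, for almost every $X$ the identity holds for all parameters at once.

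We now set $\tau=\tau(X)$ at the point of evaluation, and define $B=\hat B$, $\omega=6K_\eps*(a^2)$, and
\begin{gather*}
\beta^2=1+\frac{D+N_\eps*D}\eps,\\
S=\eps+N_\eps*\big(a^2+\eps|\nabla u|+|\tilde\rho|\big)+\int N(Y)\,|u(X-\eps Y)-u(X)|\,dY.
\end{gather*}

\paragraph{2. Pointwise estimates.}
We have
\[
(1-u^2)\nabla u=\frac{a^2}{\eps}\xi+ab-(u^2-1)_+b .
\]
Since $\xi$ is Lipschitz, the first term contributes $\omega\xi/\eps+O(N_\eps*a^2)$ to \eqref{exact}. By the Cauchy--Schwarz inequality for the positive kernel $K$, the second contributes $O(\omega^{1/2}\beta)$. The third is $O(D)$ and contributes $O(\eps\beta^2)$.

Next, $R$ is the sum of $\frac12M'(u)\tilde\rho$ and a Lipschitz function of $(X,u)$. As $\int\nabla K=0$, it follows that $(\nabla K)_\eps*R=O(S)$. The dependence of $\tau$ on $X$ makes $(P\cdot\nabla)B$ differ from $(P\cdot\nabla)\hat B$ by $O(\eps N_\eps*|\nabla u|)$. This proves \eqref{split}.

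At $X'=X-\eps Y$ we have $|\tau(X)\cdot\xi(X')|\lesssim\eps|Y|$, and so $|\tau(X)\cdot\nabla u(X')|\lesssim|b(X')|+|Y|$. Hence $|B|+|\nabla_PB|\lesssim\eps(1+N_\eps*|b|)\lesssim\eps\beta$. Similarly,
\[
\vartheta^2\omega\lesssim N_\eps*(\vartheta^2a^2)+\eps^2\lesssim\eps^2\beta^2.
\]
For the last bound in \eqref{point}, note that $|\nabla a|\lesssim|b|+a/\eps$. Gr\"onwall's inequality on segments gives, for almost every $X$ and $|Y|\le1$,
\[
a(X)\lesssim a(X-\eps Y)+\eps|Y|\int_0^1|b(X-s\eps Y)|\,ds .
\]
Average over the unit ball. The first term yields $O(\omega^{1/2})$, and the second yields $O(\eps N_\eps*|b|)$.

\paragraph{3. Integral estimates.}
The first bound in \eqref{integ} follows from $\int D\,dx\lesssim1$. If $\phi\ge0$, then since $\int|Y|N<\infty$,
\[
\int_0^t\!\!\int N_\eps*\phi\lesssim\int_0^t\!\!\int\phi+\eps\sup_{s\in\R}\int\phi(s,x)\,dx .
\]
We apply this to $D$ and $\tilde\rho^2$. By \eqref{apriori}, the terms of $S$ that do not involve $\tilde\rho$ have squared $L^2$ norm $O(\eps)$. This proves the second bound.
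\end{proof}

\section{Proof of Theorem \ref{main}}\label{s.proof}

Let $F$ be given by Proposition \ref{p.F}, and put
\[
g=f-F,\qquad q=h-2fF+F^2\ \ge\ g^2 .
\]
These functions are bounded. In this section and the next, $\nabla$, $\nabla_P$ and $\cT$ treat $f$ and $h$ as constants. With this convention, \eqref{test} applies to any expression that is affine in $(f,h)$.

\paragraph{1. A functional for the gas.}
Let $E=-\tau\cdot P$, which is comparable to $1+|p|$. Choose $E_0$ so large that $F$ and $\bar f$ vanish where $E\ge E_0$. Let $\psi_0$ be smooth and convex, with $\psi_0=0$ on $(-\infty,0]$ and $\psi_0'=1$ on $[1,\infty)$. Write $\psi$ and $\psi'$ for the values of $\psi_0$ and $\psi_0'$ at $s=E-E_0\exp(\lambda t)$.

We have $P\cdot\nabla E\le C_1p^0E$, with $C_1$ depending only on $\tau$. For large $\lambda$ it follows that $P\cdot\nabla s\le C_1p^0(s-2)$. Since $\psi_0(s)\ge(s-1)_+$, we get
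\begin{equation}\label{psi}
\cT\psi\le C_1p^0\psi+\tfrac12\psi'\,\tau\cdot\nabla M(u).
\end{equation}
Fix such a $\lambda$. Let $\kappa(E)\ge0$ be a smooth function that equals $1$ for $E\le E_1:=E_0\exp(\lambda T)+2$ and vanishes for large $E$. Define
\[
w=\kappa^4\exp(\xi\cdot P),\qquad r=(wq)^{1/2},\qquad \Theta_3=\iint(wq+\psi f)\,dp\,dx,
\]
and $\Theta=\Theta_1+\Theta_2+\Theta_3$. For $E\le E_1$ we have $w\gtrsim1$. For $E\ge E_1$ we have $q=h\le Af$ and $\psi\gtrsim p^0$. Using \eqref{interp} in the latter region, we obtain
\begin{equation}\label{qbound}
q\lesssim wq+\psi f,\qquad \int\tilde\rho^2dx\lesssim\Theta_3 .
\end{equation}

Apply \eqref{test} to $wq+\psi f$. By \eqref{apriori}, \eqref{Ferr}, \eqref{coercive} and \eqref{qbound}, the term
\[
P\cdot\nabla(wq)=q\,P\cdot\nabla w-2wg\,P\cdot\nabla F
\]
contributes at most $C\eps+C\int_0^t\Theta$. Now add \eqref{T1}, and use \eqref{psi}, $\psi'f=\psi'g$ and $\tilde\rho=\int g\,dp/p^0$. The result is
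\begin{equation}\label{balance}
\big[\Theta_1+Z+\Theta_3\big]_0^t\le C\eps+C\int_0^t\Theta-\frac12\int_0^tM'(u)\nabla u\cdot G\,dm,
\end{equation}
where
\[
G=\nabla_P(wq)+(1-\psi')g\,\tau=q\nabla_Pw-2wg\nabla_PF+(1-\psi')g\,\tau .
\]
The exchange of energy with fast particles has cancelled: $G$ vanishes outside $\supp\kappa$. All pointwise estimates below are on this bounded set of momenta.

The first two derivatives of $w$ are $O(w^{1/2})$, and $w\gtrsim1$ on the support of $1-\psi'$. Also $\xi\cdot\nabla_PE=0$, so $\xi\cdot\nabla_Pw=\chi^2w$. With the abbreviation $d=|\vartheta|+(u^2-1)_+$, \eqref{Ferr} gives
\begin{gather}
\xi\cdot G\ge r^2-C\vartheta^2-Crd,\label{gain}\\
|G|\lesssim r,\qquad|\nabla G|+|\nabla_PG|\lesssim1,\qquad|(\xi\cdot\nabla_P)G|\lesssim r+d.\label{Gbounds}
\end{gather}
The positive term in \eqref{gain} is what controls $f$ inside the wall.

To use it, we write
\[
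M'(s)=(1-s^2)\alpha(s)+\zeta(s)^2,\qquad\alpha,\zeta\in C_c^\infty(\R),\quad\alpha\ge0\text{ on }[-1,1].
\]
Such a decomposition exists: take $\zeta$ to be $\sqrt{M'}$ times a cutoff that equals $1$ near those points $\pm1$ at which $M'>0$. We treat the two parts separately.

\paragraph{2. The part of the force that vanishes at the wells.}
Where $|u|>1$ we have $\nabla u=b$, so $|(1-u^2)\alpha(u)\nabla u\cdot G|\lesssim D$. Where $|u|\le1$, \eqref{gain} and Young's inequality give
\[
-\alpha a\nabla u\cdot G\le\alpha\Big(-\frac{a^2r^2}\eps+CD+Car\,(D/\eps)^{1/2}\Big)\le CD .
\]
Thus this part contributes at most $C\int_0^t\Theta_1$ to \eqref{balance}.

\paragraph{3. The remaining part.}
Write $\zeta=\zeta(u)$. We insert \eqref{split}, in which
\[
(P\cdot\nabla)B=\cT B+O(\eps\beta|\nabla u|),\qquad|\nabla u|\lesssim\beta+a/\eps,
\]
and we use $\zeta^2G\cdot\cT B=\cT(\zeta^2G\cdot B)-B\cdot\cT(\zeta^2G)$. Since $ad=a|\vartheta|\le\eps\beta$, \eqref{Gbounds} yields
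\[
|\cT G|\lesssim1+|b|+\frac a\eps(r+d)\lesssim\beta+\frac{ar}\eps,
\qquad|\cT(\zeta^2G)|\lesssim\beta+\frac{|\zeta|ar}\eps .
\]
By \eqref{point} and the boundedness of $r$, it follows that
\[
|B\cdot\cT(\zeta^2G)|+\zeta^2r\,\eps\beta|\nabla u|
\lesssim\eps\beta^2+|\zeta|a\beta r
\lesssim\eps\beta^2+|\zeta|\omega^{1/2}\beta r .
\]
We also have $\omega^{1/2}d\lesssim\eps\beta$, so \eqref{gain} implies
\[
\frac\omega\eps\,\xi\cdot G\ge\frac{\omega r^2}\eps-C\eps\beta^2-C\omega^{1/2}\beta r .
\]
Collecting these estimates,
\begin{align*}
-\zeta^2\nabla u\cdot G
&\le\cT(\zeta^2G\cdot B)-\frac{\zeta^2\omega r^2}\eps+C\big(|\zeta|\omega^{1/2}\beta r+\eps\beta^2+Sr\big)\\
&\le\cT(\zeta^2G\cdot B)+C\big(\eps\beta^2+S^2+r^2\big).
\end{align*}
The expression $\zeta^2G\cdot B$ is affine in $(f,h)$. Its coefficients are allowed in Lemma \ref{l.test}, by the regularity of $B$ and $u$. The resulting boundary terms satisfy
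\[
\iint|\zeta^2G\cdot B|\,dp\,dx\lesssim\|\eps\beta\|_{L^2}\,\Theta_3^{1/2}\lesssim(\eps\Theta_3)^{1/2}.
\]
Using \eqref{integ} and \eqref{qbound}, we conclude that
\[
-\int_0^t\zeta^2\nabla u\cdot G\,dm\le\Theta_3(t)+\Theta_3(0)+C\eps+C\int_0^t\Theta .
\]

\paragraph{4. Conclusion.}
Insert the last two steps in \eqref{balance}, use the bound on $Z$, and add a large multiple of \eqref{T2}. This gives $\Theta(t)\lesssim\Theta(0)+\eps+\int_0^t\Theta$, and hence $\Theta(t)\lesssim\Theta(0)+\eps$.

By \eqref{F1}, $|F-\bar f|\lesssim|u-\bar u|$. At $t=0$ we have $q=g^2$ and $\psi f=\psi|f-\bar f|$. Together with \eqref{coercive}, these facts show that $\Theta(0)\lesssim\delta$. The estimate for $D$ follows.

Finally, the set $\{u\bar u\le0\}$ has measure $O(y+\Theta_2/y)$ for every $y>0$, by \eqref{coercive}. Therefore
\begin{equation}\label{final}
\|u-\bar u\|_{L^2}^2\lesssim\|1-u^2\|_{L^2}^2+\big|\{u\bar u\le0\}\big|\lesssim\eps+\Theta_2^{1/2}.
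\end{equation}
By \eqref{qbound}, $\|f-\bar f\|^2_{L^2}\lesssim\Theta_3+\|u-\bar u\|_{L^2}^2$. This proves the theorem. \qed

\section{Proofs of Theorem \ref{second} and Corollary \ref{runaway}}

The function $\cP_{\rm in}$ is smooth in $(X,\nu)$. Indeed, locally a Lorentz transformation depending smoothly on $\nu$ turns $k$ into a coordinate of $p$ and preserves $dp/P^0$. Write $\Gamma$ as a graph over a timelike hypersurface with the given Cauchy data. Then \eqref{law} is a quasilinear wave equation with smooth coefficients, and it has a smooth local solution \cite{HKM}.

Near $\Gamma$, for $P\in\cA$, put $\kin=(I-M_-)^{1/2}$ and $J=I-M_+$, so that $J\le k^2\le\kin^2$. Define
\[
F^{\rm in}(X,P)=1_{\{k>0\text{ or }J<0\}}\,\fin(X,\Pi+\kin\nu).
\]
For fixed $\Pi$, the indicator selects an interval of values of $k$. Its length is $2\kin$ if $J<0$, and $\kin-\sqrt J$ if $J>0$. Since $dP=d\Pi\,dk$, and $d\Pi=|k|\,dp/P^0$ on a shell,
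\begin{equation}\label{Fin}
\int_\cA F^{\rm in}dP=\cP_{\rm in}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{second}(i)]
For $X\in\Gamma$ with $|t|\le T$ and $(X,P)\in\supp\fin$, let $P'$ be the outgoing momentum determined by \eqref{snell}. If $T$ is small, $k$ stays away from $0$ and $k_*$. So $P\mapsto P'$ is a diffeomorphism near the support, and $|\nu\cdot P'|\gtrsim1$. After decreasing $T$, the function $z$ is strictly monotone along each half-line $\{X+sP':s\ge0\}$ up to time $T$.

These half-lines therefore leave $\Gamma$ transversally and do not return. It follows that $(X,P',s)\mapsto(X+sP',P')$ is an injective local diffeomorphism. Assign to each half-line the value $\fin(X,P)$, multiplied by a smooth function of its starting time that equals $1$ for $t\ge0$ and $0$ for $t\le-T/2$. Extending by zero, we obtain smooth solutions $f^{\rm out}_\pm$ of the transport equations in $\overline\Omega_\pm$.

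The functions $f_-=\fin+f_-^{\rm out}$ and $f_+=f_+^{\rm out}$ satisfy \eqref{snell} for $0\le t\le T$. By \eqref{F1} and \eqref{F2}, the associated $F$ equals $F^{\rm in}$ on $\Gamma\times\cA$. Hence $\cP=\cP_{\rm in}$ by \eqref{F3} and \eqref{Fin}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{runaway}]
Here $\nu=-\gamma(\dot\varrho,x/|x|)$, which gives \eqref{ode} and $k\ge\gamma(\dot\varrho P^0-|p|)$. For large $\gamma$ we thus have $k\gtrsim\gamma$ on $\supp n$. All particles are then transmitted, and
\[
\cP_{\rm in}(\gamma)=\int\frac{k\,k_*^2}{k+\sqrt{k^2-k_*^2}}\,n\,\frac{dp}{P^0}.
\]
So the right side of \eqref{ode} is at most $\mathcal B$ for large $\gamma$, and it tends to $\mathcal B$. This settles the case $\mathcal B\le0$.

If $\mathcal B>0$, take $\gamma_0$ so large that the right side is at least $\mathcal B/2$ for $\gamma\ge\gamma_0$, and let $\varrho_0=4\sigma\gamma_0/\mathcal B$. Then $\gamma$ cannot decrease to $\gamma_0$. Integrating \eqref{ode} against $\varrho^2d\varrho$ shows that the solution is global, that $\gamma\to\infty$, and then that $\gamma/\varrho\to\mathcal B/(3\sigma)$.

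A transmitted particle has energy $P^0+\gamma\dot\varrho\,(k-\sqrt{k^2-k_*^2})$, which is bounded uniformly in large $\gamma$. Its speed is therefore bounded away from $1$. If $\gamma_0$ is large enough, it never catches up with the wall. The construction in the preceding proof then applies on any interval $[0,T]$, with the cutoff placed in a short interval of negative times.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}(ii)]
Now $P$ always lies in $\cA$, and $a\gtrsim1$ wherever $M'(u)\ne0$ or $M_-<M(u)<M_+$. By \eqref{apriori}, this happens on a set of measure $O(\eps)$ at each time. We repeat Step 1 of Section \ref{s.proof} with a discontinuous $F$, and with a weight that vanishes at the discontinuity and on the outgoing particles.

\paragraph{1. The weight and the comparison density.}
Let $\Sigma'=\{(X,\Pi):(X,P)\in\Sigma\}$. By compactness, $\Sigma'$ has a bounded neighborhood $\mathcal U$ on which $\kin\gtrsim1$, and on which $z''(P,P)>0$ whenever $\mu=M_+$ and $|k|$ is small enough. There we put
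\[
w_*=c\Big(k_+(k^2-J)+\big(J_-+J_+1_{\{k<0\}}\big)(k+\kin)\Big),
\]
with $c>0$ so small that $w_*\le1$. On $\cA$ this function is nonnegative and continuous, with bounded derivatives off $\{k=0\}\cup\{J=0\}$. It vanishes on $\{k\le0,\ J=0\}$, the set where $F^{\rm in}$ jumps, and
\begin{equation}\label{wk}
\partial_kw_*\ge c|J| .
\end{equation}

On the two shells we have $P\cdot\nabla w_*\le Cw_*$. Indeed, for $\mu=M_-$ we have $w_*=0$ if $k<0$ and $w_*\gtrsim1$ if $k>0$. For $\mu=M_+$ we have $w_*=c\,k_-^2(k+\sqrt{k^2+k_*^2})$. This is zero for $k\ge0$ and positive for $k<0$. It is nonincreasing near $k=0$, where $P\cdot\nabla k=z''(P,P)>0$.

Let $\phi(X,\Pi)$ be smooth, equal to $0$ near $\Sigma'$ and to $3$ outside a compact subset of $\mathcal U$. Let $\eta_0$ be smooth and nonincreasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put $\eta=\eta_0(\phi-\lambda't)$, with $\lambda'$ so large that $P\cdot\nabla\eta\ge0$. For $T\le1/\lambda'$, $\eta$ is supported in $\mathcal U$. Define
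\[
w_1=1-\eta(1-w_*),\qquad w=\kappa^4\exp(\xi\cdot P)\,w_1 .
\]
Then $P\cdot\nabla w_1\le Cw_1$ on both shells.

Take a cutoff $\theta(z)$ equal to $1$ near $0$. If $T$ and $\supp\theta$ are small, then $k>0$ and $\eta=1$ on the support of $\theta\fin$. Set
\[
F=\theta F^{\rm in}+(1-\theta)\,\frac{M_+-\mu}{M_+-M_-}\,\fin(X,p).
\]
Wherever $w_1>0$, we have $F=\fin$ on the shell $\mu=M_-$, and $F=0$ on the shell $\mu=M_+$.

\paragraph{2. The balance law.}
The functions $w$, $wF$ and $wF^2$ are continuous. They have bounded derivatives off $\{k=0\}\cup\{J=0\}$, which meets each shell in a null set. So Lemma \ref{l.test} applies to $wq$. In a local orthonormal frame containing $\nu$, the indicator in $F^{\rm in}$ does not depend on $X$. Thus $\rho_F$ is continuous, and smooth in $X$ uniformly in $\mu$. By \eqref{Fin}, Proposition \ref{p.field} applies.

On the shells, Step 1 gives $P\cdot\nabla(wq)\le Cw_1q\le C(wq+\psi f)$. Off the shells, $P\cdot\nabla(wq)$ is bounded, and this case contributes $O(\eps)$. Therefore \eqref{balance} holds, with $G=\nabla_P(wq)+(1-\psi')g\tau$. At $t=0$, $wq$ vanishes outside an $O(\eps)$ neighborhood of the wall, so $\Theta(0)\lesssim\eps$.

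\paragraph{3. The force term.}
Where $|\vartheta|\gtrsim1$ we have $|M'(u)\nabla u|\lesssim D$, so it suffices to work near $\Gamma$. Put $r=\kappa^2q^{1/2}$, $j=\min(1,|J|)$ and $l=|\log\eps|$. Since $|\xi\cdot\nabla_PF|\lesssim|\vartheta|$ almost everywhere, \eqref{wk} gives
\[
|G|\lesssim r,\qquad\xi\cdot G\ge c\,jr^2-C\vartheta^2-C|\vartheta|r .
\]
Hence
\begin{equation}\label{layer}
-M'(u)\nabla u\cdot\int G\,\frac{dp}{p^0}\le M'(u)\Big(-\frac c\eps\int jr^2dp+C(D/\eps)^{1/2}\int r\,dp\Big)+CD .
\end{equation}

Write $J=k^2-y$, where $y=M_+-M(u)$. Since $M_+-M$ is nonnegative with bounded second derivative, $M'(u)\lesssim\sqrt y$. In a bounded set of momenta, $\{|J|\le\eps\}$ has measure $O(\sqrt\eps)$. On the complement of this set, $|J|\ge\sqrt y\,\big||k|-\sqrt y\big|$ and $\big||k|-\sqrt y\big|\gtrsim\eps$, so the integral of $1/j$ over the complement is $O(l/\sqrt y)$. By the Cauchy--Schwarz inequality,
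\[
M'(u)\Big(\int r\,dp\Big)^2\lesssim\eps+l\int jr^2dp .
\]
Young's inequality now bounds the right side of \eqref{layer} by $ClD+CM'(u)$, and $\int M'(u)\,dx\lesssim\eps$.

As in Step 4 of Section \ref{s.proof}, we obtain $\Theta(t)\lesssim\eps+l\int_0^t\Theta$. Thus $\Theta(t)\lesssim\eps^{1-Ct}$, which is at most $\eps^{1/2}$ after decreasing $T$. Together with \eqref{final}, this completes the proof.
\end{proof}

\end{document}
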